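# Lipschitz random surfaces are localised in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniformly random graph homomorphisms from $\mathbb Z^d$ to $\mathbb Z$ have bounded variance for every $d\ge3$, and deduce that uniform proper 3-colourings of $\mathbb Z^d$ have long-range order for every $d\ge 3$. Both statements were previously known only in sufficiently high dimension. On the torus, we also prove bounded variance for integer Lipschitz functions with any even convex potential, and for uniform real Lipschitz functions (the hammock potential).

## 1. Introduction

### Models

Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, with $d\ge2$ and $L\ge 8$ even. Let $\mathbb P$ be the probability measure on functions $h$ on $\mathbb T$, modulo additive constants, with density proportional to
$$W(h)=\prod_{\{x,y\}\text{ edge}}w(h_x-h_y).$$
We call $h$ *admissible* if $W(h)>0$. We consider two cases.

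* **Discrete models.** Here $h$ is integer-valued and $M\ge1$ is an integer. The weight $w$ is even, positive and log-concave on $\{-M,-M+2,\dots,M\}$, and zero elsewhere. We normalise $\max w=1$. For $M=1$, $h$ is a uniform *homomorphism* to $\mathbb Z$. For $M=2m$, $h/2$ is an integer $m$-Lipschitz function with an arbitrary even convex potential, including the uniform case.
* **The hammock model.** Here $h$ is real-valued, $w=\mathbf 1_{[-1,1]}$, and $M=1$.

### Previous results

Homomorphisms on $\mathbb Z^2$ are delocalised [CPST]. They are conjectured to be localised for all $d\ge3$; see [CPST] and [PS1, §2.3]. Peled [Pe] proved this for sufficiently large $d$.

Long-range order for 3-colourings is the zero-temperature case of a conjecture attributed to Kotecký. It was proved for sufficiently large $d$ by Peled [Pe] and by Galvin, Kahn, Randall and Sorkin [GKRS]. The extensions [FS, PS2] also require large $d$.

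Sheffield [Sh, §10.2.2] conjectured localisation in $d\geq 3$ for integer height functions with convex potentials, at all slopes. Adhikari, Gheissari and Peled [AGP] recently proved this when two coordinate directions have zero slope and even, low-temperature interactions. Infrared bounds give localisation at all temperatures for certain positive definite weights [FSS, BFL, H]. Neither approach covers uniform homomorphisms or uniform Lipschitz functions.

For real heights, the conjecture goes back to Brascamp, Lieb and Lebowitz [BLL], who singled out the hammock potential. Miłoś and Peled [MiP] proved that the hammock model delocalises for $d=2$. Magazinov and Peled [MaP] proved localisation on tori of dimension $d\ge3$ under a strict convexity assumption that excludes it. To my knowledge, localisation of the hammock model was not known in any dimension.

### New results

For $k\in(\frac{2\pi}L\mathbb Z/2\pi\mathbb Z)^d\setminus\{0\}$, put $S(k)=L^{-d}\,\mathbb E\big|\sum_xe^{ik\cdot x}h_x\big|^2$. Constants $c,C>0$ depend only on $d$ and $w$.

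**Theorem 1.**

1. For $d\ge3$, every discrete model and the hammock model satisfy $\mathbb E(h_x-h_y)^2\le C$ for all $L,x,y$.
2. For $d\ge2$, every discrete model satisfies the infrared bound $S(k)\sum_j\sin^2k_j\le C$.
3. For $d\ge3$, every discrete model has a Gibbs measure on height functions on $\mathbb Z^d$ that has finite second moments and is invariant under even translations.

A *domain* is a finite set $\Lambda\subset\mathbb Z^d$ with connected complement whose outer vertex boundary $\partial\Lambda$ consists of even vertices. Odd-radius $\ell^1$-balls about $0$ are examples. Let $\mu_\Lambda$ be uniform on the homomorphisms on $\Lambda\cup\partial\Lambda$ that vanish on $\partial\Lambda$.

Every proper 3-colouring of $\mathbb Z^d$ is the reduction modulo 3 of a homomorphism, unique up to adding a multiple of 3 [PS1, §2.3]. Hence, under $\mu_\Lambda$, the function $f=h\bmod 3$ is a uniform proper 3-colouring with colour $0$ on $\partial\Lambda$.

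**Theorem 2.** Let $d\ge3$.

1. We have $\sup_{\Lambda,x}\mu_\Lambda(h_x^2)<\infty$, and $\mu_\Lambda$ converges to a Gibbs measure $\mu$ as $\Lambda\uparrow\mathbb Z^d$.
2. There are $\varepsilon,\varepsilon'>0$ such that $\mu(f_x=0)=\frac13+\varepsilon$ for even $x$ and $\mu(f_x=0)=\frac13-\varepsilon'$ for odd $x$.
3. The law of $f$ under $\mu$ has maximal entropy. Permuting colours and sublattices therefore gives six distinct maximal-entropy Gibbs measures. The 3-colouring shift on $\mathbb Z^d$ has at least three ergodic measures of maximal entropy.

We do not treat nonzero slopes, unbounded gradients, or the positive-temperature Potts model.

### Method

Our argument resembles Lammers' analysis [La] of a walk on height functions on a torus, where $f$ and $g$ are neighbours if $|f-g|\equiv1$. He follows the average height and reduces its long-time fluctuations to a one-step second moment. He does this by replacing the average height with a corrected observable whose drift cancels under a sign-reversing involution, and by showing that exceptional geometry is rare.

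The successive slices of a homomorphism on $\mathbb T$ form a closed walk for exactly this neighbour relation. Section 2 reduces localisation to a one-step variance of the total height of a slice. Section 4 adds a correction to that total height, so that terms cancel under reversal of moves. The correction is *monotone*, so by the FKG inequality it can only increase the variance. The moves stay inside a hyperplane, so moves of radius $r$ cost a factor $e^{Cr^{d-1}}$. Section 3 shows that they are needed with probability at most $Ce^{-cr^d}$.

Section 2 is in the spirit of [FSS] and of the sliding-scale infrared bound of [AD]. Section 3 is a form of the chessboard estimate [FILS]. The moves are inspired by the tower moves of [LRS].

## 2. Reduction to one step

Let $\Pi=\{x_1=0\}$ and $\Pi'=\{x_1=L/2\}$. Fix the additive constant by setting $h=0$ at one vertex of $\Pi'$. Let $\mathcal F$ be generated by the heights on $\Pi\cup\Pi'$, and let $\theta$ be the reflection $x_1\mapsto-x_1$. We use two standard facts.

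**Reflection positivity.** Given $\mathcal F$, the two halves of the torus are independent and are mirror images in law. So if $F$ depends only on height differences in one closed half, then
$$\mathbb E\big[F\cdot\overline{F\circ\theta}\big]=\mathbb E\big|\mathbb E[F\mid\mathcal F]\big|^2\ge|\mathbb EF|^2.\tag{1}$$
The same holds for reflection in any coordinate hyperplane through vertices.

**FKG.** Call a function *increasing* if it is nondecreasing on admissible configurations when the heights on $\Pi\cup\Pi'$ are fixed. For two such configurations, log-concavity of $w$ gives $W(h\vee h')W(h\wedge h')\ge W(h)W(h')$. Hence increasing functions are nonnegatively correlated given $\mathcal F$ [FKG, Pr].

For $y\in\Pi$, define
$$\Gamma(y)=\mathbb E\operatorname{Cov}(h_{e_1},h_{y+e_1}\mid\mathcal F),\qquad\widehat\Gamma(q)=\sum_{y\in\Pi}e^{iq\cdot y}\,\Gamma(y).$$
The function $\Gamma$ is even and positive semidefinite, and it is nonnegative by FKG. Thus $0\le\widehat\Gamma(q)\le\widehat\Gamma(0)$.

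**Lemma 3.** For $k=(k_1,q)\neq0$, we have $S(k)\sin^2k_1\le2\widehat\Gamma(q)$.

*Proof.* Put
$$J_t=\sum_{y\in\Pi}e^{iq\cdot y}\big(h_{y+(t+1)e_1}-h_{y+(t-1)e_1}\big),\qquad a(t)=\mathbb E\,J_t\overline{J_0}.$$
Given $\mathcal F$, the variable $J_0$ is a difference of two independent copies of one variable. So $a(0)=2L^{d-1}\widehat\Gamma(q)$.

For $1\le t\le L/2-1$, the variable $J_t$ depends on one closed half, and $J_t\circ\theta=-J_{-t}$. By (1), $a(2t)\le0$. Since $\sum_{t\text{ even}}J_t=0$, it follows that $\sum_{t\text{ even}}|a(t)|=2a(0)$. Therefore
$$\mathbb E\Big|\sum_{t\text{ even}}e^{ik_1t}J_t\Big|^2\le La(0),$$
and likewise for odd $t$. Combining the two parities,
$$4L^dS(k)\sin^2k_1=\mathbb E\Big|\sum_te^{ik_1t}J_t\Big|^2\le4La(0)=8L^d\,\widehat\Gamma(q).\qquad\square$$

Let $\bar h$ be the average of $h$ over $\mathbb T$, and $\bar h_n$ its average over $\{1,\dots,n\}^d$.

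**Lemma 4.** Let $d\ge3$, and suppose that
$$\sum_{y,z\in A}\Gamma(y-z)\le C|A|^{5/4}\quad\text{for all }A\subset\Pi.\tag{2}$$
Then $\mathbb E(h_x-\bar h)^2\le C$, and $\mathbb E(\bar h_n-\bar h)^2\le Cn^{-1/2}$ for even $n\le L$.

*Proof.* For $R=2,4,8,\dots$, let $\mathcal K_R=\{k:1/R<\max_j|\sin k_j|\le2/R\}$. These sets cover all $k\notin\{0,\pi\}^d$, and they are empty for $R>L/2$.

Let $A\subset\Pi$ be a cube with $R^{d-1}$ vertices, let $q_0\in\{0,\pi\}^{d-1}$, and put $g(y)=e^{iq_0\cdot y}\mathbf 1_A(y)$. Plancherel's identity, $\Gamma\ge0$ and (2) give
$$L^{1-d}\sum_q\widehat\Gamma(q)|\hat g(q)|^2\le CR^{5(d-1)/4}.$$
If $\|q-q_0\|_\infty\le\pi/R$, then $|\hat g(q)|\ge(2R/\pi)^{d-1}$. Summing over $q_0$,
$$L^{1-d}\sum_{q:\ \max_j|\sin q_j|\le2/R}\widehat\Gamma(q)\le CR^{-3(d-1)/4}\le CR^{-3/2}.$$
There are at most $2L/R$ values of $k_1$ with $1/R<|\sin k_1|\le2/R$. Lemma 3 and the symmetry between coordinates now give
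$$L^{-d}\sum_{k\in\mathcal K_R}S(k)\le CR^{-1/2}.\tag{3}$$

For nonzero $k\in\{0,\pi\}^d$, pairing adjacent vertices shows that $L^{-d}S(k)\le M^2$. The first claim follows, because $\mathbb E(h_x-\bar h)^2=L^{-d}\sum_{k\ne0}S(k)$.

For $\bar h_n-\bar h$, the term $S(k)$ is multiplied by $|n^{-d}\sum_{x\in\{1,\dots,n\}^d}e^{ik\cdot x}|^2$. This factor vanishes on $\{0,\pi\}^d\setminus\{0\}$ and is at most $\min(1,2R/n)^2$ on $\mathcal K_R$. The second claim follows from (3). ∎

## 3. Steep segments are rare

**Lemma 5.** In every model, for all $y\in\mathbb T$ and $r\ge0$,
$$\mathbb P\big(\exists z:\ \operatorname{dist}(y,z)=r,\ |h_y-h_z|\ge M(r-3)\big)\le Ce^{-cr^d}.$$

*Proof.* Call $x$ *straight* if $|h_{x+e_1}-h_{x-e_1}|>2M-\frac14$. For $A\subset\mathbb T$, put
$$b(A)=|A|-\#\{x\in A:\ x+e_1\in A,\ x-e_1\in A,\ x\text{ is straight}\}.$$
This depends only on height differences in $A$, and $b(A\cup A')\le b(A)+b(A')$.

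*Step 1: the whole torus.* Pin one height. For the other heights, use counting measure in the discrete models and twice Lebesgue measure in the hammock model.

The partition function is then at least $\kappa^{L^d/2}$ for some constant $\kappa>1$. In a discrete model, set all even heights to $0$ and take $\kappa=\sum_sw(s)^{2d}$. In the hammock model, restrict all heights to $[-\frac12,\frac12]$ and take $\kappa=2$.

Now prescribe the set of non-straight vertices. Choose the heights on the layers $x_1=0,1$ along a spanning tree, and then choose the other layers in order. Each height ranges over a set of measure at most $4M$. If $x$ is straight, then given $h_{x-e_1}$ and $h_x$, the height $h_{x+e_1}$ ranges over a set of measure at most $1$. Since $W\le1$,
$$\mathbb P\big(b(\mathbb T)\le\alpha L^d\big)\le\kappa^{-L^d/2}(4M)^{\alpha L^d+2L^{d-1}}\sum_{j\le\alpha L^d}\binom{L^d}j\le e^{-cL^d}\tag{4}$$
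for a small constant $\alpha>0$ and all large $L$.

*Step 2: cubes.* Let $Q_n$ be the image of $\{0,\dots,n\}^d$ in $\mathbb T$, and put $p(n,t)=\mathbb P(b(Q_n)\le t)$. Applying (1) once in each direction and using subadditivity of $b$, we get
$$p(n,t)^{2^d}\le p(2n,2^dt)\qquad(n\le L/2).$$
For $L/2\le n\le L$ we also have $b(Q_{L/2})\le b(Q_n)+2L^{d-1}$.

Put $\eta=2^{-d-1}\alpha$. Given $n\le L/2$, let $j\geq 0$ be minimal with $2^jn\ge L/2$. Double the cube $j$ times, restrict to $Q_{L/2}$, and double once more. This gives
$$p(n,\eta n^d)^{2^{d(j+1)}}\le\mathbb P\big(b(\mathbb T)\le2^d(\eta L^d+2L^{d-1})\big).$$
Since $2^{j+1}\le2L/n$, (4) yields a constant $n_0$ such that
$$p(n,\eta n^d)\le e^{-cn^d}\qquad(n_0\le n\le L/2).\tag{5}$$

*Step 3: segments.* We may assume that $r$ is large. Put $m=\lceil r/d\rceil$. If $z$ is as in the statement, then $m\le L/2$ and some vertex $y'=y\pm me_i$ lies on a geodesic from $y$ to $z$. The Lipschitz property gives $|h_y-h_{y'}|\ge M(m-3)$. By symmetry, it suffices to bound the probability that $h_{me_1}-h_0\ge M(m-3)$.

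Assume this event. Let $K$ be a large integer constant and put $n=\lfloor m/K\rfloor\geq 1$. For every $v\in\{0\}\times\{0,\dots,n\}^{d-1}$, the Lipschitz property gives
$$h_{v+me_1}-h_v\ge Mm-3Mdn.$$
So the nonnegative deficits $M-(h_{x+e_1}-h_x)$ along the segment from $v$ to $v+me_1$ sum to at most $3Mdn$. The two deficits at a non-straight vertex sum to at least $\frac14$. Hence each segment has at most $24Mdn$ non-straight interior vertices.

One of the cubes $Q=Q_n+jne_1$, $0\le j<K$, therefore satisfies
$$b(Q)\le(24Mdn/K+2)(n+1)^{d-1}\le\eta n^d,$$
provided $K$, and then $r$, is large enough. A union bound and (5) finish the proof. ∎

## 4. The discrete models

For $y\in\Pi$, let $B_r(y)=\{z\in\Pi:\operatorname{dist}(y,z)\le r\}$, and write $B_r=B_r(0)$. Note that $|B_r|\le(2r+1)^{d-1}$.

**Proposition 6.** In every discrete model, $\widehat\Gamma(0)\le C$.

*Proof.* Say that $h$ is *$(y,r)$-steep* if some $z\in\Pi$ at distance $r$ from $y$ satisfies $|h_y-h_z|\ge M(r-3)$. For admissible $h$, define the rate
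$$a_{y,r}(h,h')=\mathbf 1[h\text{ and }h'\text{ are }(y,r)\text{-steep}]\,\min\Big(1,\frac{W(h')}{W(h)}\Big).$$
Let $\Delta_{y,r}$ be the set of nonzero functions $\delta:\mathbb T\to\{0,2,\dots,2M\}$ supported in $B_r(y)$. Let $w_{\min}$ be the least positive value of $w$, and put $\lambda=w_{\min}^{-2d}$. Define
$$D_{y,r}(h)=\sum_{\delta\in\Delta_{y,r}}\big(a_{y,r}(h,h+\delta)-a_{y,r}(h,h-\delta)\big),\qquad\Phi=\sum_{r\ge0}\lambda^{|B_r|}\sum_{y\in\Pi}D_{y,r}.$$
Only finitely many $r$ contribute. The function $\Phi$ is our corrected version of
$$F=\tfrac12\sum_{y\in\Pi}(h_{y+e_1}+h_{y-e_1}).$$

*Step 1: $\mathbb E\Phi^2\le C|\Pi|$.* The product $W(h)a_{y,r}(h,h')$ is symmetric in admissible $h$ and $h'$. Pairing each move $h\to h+\delta$ with its reverse therefore shows that $\mathbb E[D_{y,r}G]=0$ whenever $G$ does not depend on the heights in $B_r(y)$.

The function $D_{y',r}$ depends only on heights within distance $r+1$ of $y'$. So $D_{y,r}$ and $D_{y',r}$ are orthogonal when $\operatorname{dist}(y,y')>2r+1$. Also $|D_{y,r}|\le(M+1)^{|B_r|}$, and $D_{y,r}=0$ unless $h$ is $(y,r)$-steep. By Lemma 5 and the triangle inequality,
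$$\|\Phi\|_2\le C|\Pi|^{1/2}\sum_{r\ge0}|B_{2r+1}|^{1/2}\big(\lambda(M+1)\big)^{|B_r|}e^{-cr^d}\le C|\Pi|^{1/2}.$$

*Step 2: every signed term of $\Phi$ is increasing.* Fix the heights on $\Pi\cup\Pi'$. This fixes the steepness indicators and the weights of the edges inside $\Pi$. The remaining factor of $W(h+\delta)/W(h)$ is
$$\prod_{z\in\Pi}\prod_\pm\frac{w(h_{z\pm e_1}-h_z-\delta_z)}{w(h_{z\pm e_1}-h_z)}.$$
This is increasing, because $w$ is log-concave and $\delta\ge0$. So $a_{y,r}(h,h+\delta)$ is increasing. In the same way, $-a_{y,r}(h,h-\delta)$ is increasing.

*Step 3: $\Phi-F$ is increasing.* Keep the heights on $\Pi\cup\Pi'$ fixed. For $y\in\Pi$ and $1\le j\le M$, define $\delta$ to be zero off $\Pi$, and on $\Pi$ by
$$h_z+\delta_z=\max\big(h_z,\ h_y+2j-M\operatorname{dist}(y,z)\big).$$
By parity and the Lipschitz property, $\delta$ takes values in $\{0,2,\dots,2j\}$, and $\delta_y=2j$.

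Let $z$ be a farthest point from $y$ in the support of $\delta$, and put $r=\operatorname{dist}(y,z)$. Then $h_y-h_z>M(r-2)$ and $(h+\delta)_y-(h+\delta)_z=Mr$. So $\delta\in\Delta_{y,r}$, and both $h$ and $h+\delta$ are $(y,r)$-steep.

We claim that $h+\delta$ is admissible exactly on the event
$$E^+_{y,j}=\{\min(h_{y+e_1},h_{y-e_1})\ge h_y+2j-M\}.$$
The two edges from $y$ that leave $\Pi$ make this condition necessary. Conversely, assume it. On $\Pi$, the function $h+\delta$ is a maximum of two $M$-Lipschitz functions with the same parities, so the edges inside $\Pi$ have positive weight. For every $z\in\Pi$,
$$h_{z\pm e_1}\ge h_{y\pm e_1}-M\operatorname{dist}(y,z)\ge h_y+2j-M\operatorname{dist}(y,z)-M.$$
Together with $|h_{z\pm e_1}-h_z|\le M$, this gives $|h_{z\pm e_1}-h_z-\delta_z|\le M$. The claim follows.

At most $2d|B_r|$ edge weights change. So the increasing function $u=\lambda^{|B_r|}a_{y,r}(h,h+\delta)$ is at least $1$ on $E^+_{y,j}$ and vanishes elsewhere. Hence $u-\mathbf 1_{E^+_{y,j}}=(u-1)_+$ is increasing.

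Symmetrically, there is a downward term $-u'$ of $\Phi$ for which $-u'+\mathbf 1_{E^-_{y,j}}$ is increasing, where
$$E^-_{y,j}=\{\max(h_{y+e_1},h_{y-e_1})\le h_y-2j+M\}.$$
Different pairs $(y,j)$ select different terms of $\Phi$, and all other terms are increasing by Step 2. Finally,
$$\sum_{j=1}^M\big(\mathbf 1_{E^+_{y,j}}-\mathbf 1_{E^-_{y,j}}\big)=\tfrac12(h_{y+e_1}+h_{y-e_1})-h_y.$$
Since $h_y$ is fixed, $\Phi-F$ is increasing.

*Step 4: conclusion.* FKG gives $\operatorname{Cov}(F,\Phi-F\mid\mathcal F)\ge0$, so $\operatorname{Var}(F\mid\mathcal F)\le\operatorname{Var}(\Phi\mid\mathcal F)$. By conditional independence of the two halves,
$$\tfrac12|\Pi|\,\widehat\Gamma(0)=\mathbb E\operatorname{Var}(F\mid\mathcal F)\le\mathbb E\Phi^2\le C|\Pi|.\qquad\square$$

Proposition 6 and Lemma 3 prove Theorem 1(2). Since $\Gamma\ge0$, the proposition also implies (2). Lemma 4 then proves Theorem 1(1) for the discrete models.

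## 5. The hammock model

We prove (2), with integration by parts in place of the pairing of moves. For $y\in\Pi$, write
$$X_y=h_y,\qquad Y_y=h_{y+e_1},\qquad Z_y=h_{y+2e_1}.$$

Let $H=\{0<x_1<L/2\}$. Given $\mathcal F$, the vector $h|_H$ is uniform on a polytope $\mathcal P\subset\mathbb R^H$, which almost surely has nonempty interior. If $x\in H$ has a neighbour $x^*\in\Pi\cup\Pi'$, put $\xi_x=h_x-h_{x^*}$. Its conditional density is
$$\rho_x(s)=\operatorname{Vol}_{|H|-1}(\mathcal P\cap\{\xi_x=s\})/\operatorname{Vol}(\mathcal P),\qquad s\in[-1,1].$$
For $y,z\in\Pi$, put
$$\gamma_y=\rho_{y+e_1}(1)+\rho_{y+e_1}(-1),\qquad K_{yz}=\operatorname{Cov}(Y_y,Y_z\mid\mathcal F)\ge0.$$

**Lemma 7.** For every $z\in\Pi$, we have $\sum_{y\in\Pi}\gamma_yK_{yz}\le2$.

*Proof.* Work conditionally on $\mathcal F$, and put $G=Y_z-\mathbb EY_z$. When $\rho_x(s)>0$, let $\psi_x(s)$ be the average of $G$ over $\mathcal P\cap\{\xi_x=s\}$. The polytope is closed under coordinatewise maximum and minimum. By the Holley–Preston inequality [Pr], the uniform measures on these slices increase stochastically with $s$. So $\psi_x$ is nondecreasing.

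Apply the divergence theorem to the vector field $G\cdot(1,\dots,1)$. Facets that come from edges inside $H$ are parallel to $(1,\dots,1)$ and contribute nothing. Thus
$$1=\sum_x\big(\rho_x(1)\psi_x(1)-\rho_x(-1)\psi_x(-1)\big),\tag{6}$$
where terms with vanishing density are omitted.

We have $\mathbb E\psi_x(\xi_x)=0$ and $|\xi_x|\le1$. So if $\rho_x(1)>0$, then
$$0\le\operatorname{Cov}(G,\xi_x)\le\mathbb E|\psi_x(\xi_x)|=2\,\mathbb E\,\psi_x(\xi_x)_+\le2\psi_x(1).$$
Likewise, $0\le\operatorname{Cov}(G,\xi_x)\le-2\psi_x(-1)$ if $\rho_x(-1)>0$. Insert these bounds into (6). ∎

**Lemma 8.** We have $\mathbb E\gamma_y^{-3/4}\le C$.

*Proof.* Take $y=0$, and write $|z|=\operatorname{dist}(0,z)$. Given all other heights, $h_x$ is uniform on an interval $I_x$ of length at most $2$.

Let $\mathcal E$ be the event that the neighbours of $e_1$ all have height at least $X_0$, or all have height at most $X_0$. On $\mathcal E$, the interval $I_{e_1}$ contains $X_0+1$ or $X_0-1$. By Fubini's theorem, $\gamma_0\ge\frac12\mathbb P(\mathcal E\mid\mathcal F)$.

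Let $\mathcal G\supset\mathcal F$ be generated by all heights outside the layer $x_1=1$. By Jensen's inequality and the symmetry $h\mapsto-h$, it suffices to prove
$$\mathbb E\big[\mathbb P(\mathcal E\mid\mathcal G)^{-3/4};\ Z_0\ge X_0\big]\le C.\tag{7}$$

*Step 1: a lower bound on $\mathbb P(\mathcal E\mid\mathcal G)$.* Assume $Z_0\ge X_0$. For $z\in\Pi$, put
$$u_z=Y_z-X_0-1+|z|,\qquad t_z=\min\big(1,\ X_z-X_0+|z|,\ Z_z-Z_0+|z|\big).$$
The numbers $t_z$ are nonnegative and do not decrease along edges directed away from $0$. If $u_z\ge0$ whenever $|z|=1$, then $\mathcal E$ holds.

Let $\mathbf r$ be the least integer $r\ge1$ such that $X_z-X_0+|z|\ge3$ for all $z\in\Pi$ with $|z|=r$. This condition may hold vacuously. Then $\mathbf r\ge2$ is $\mathcal G$-measurable, and Lemma 5 at radius $r-1$ gives
$$\mathbb P(\mathbf r=r)\le Ce^{-cr^d}.\tag{8}$$
Write $r=\mathbf r$ for the rest of this step. Since $Y_z\ge X_z-1$, every admissible configuration has $u_z\ge-2$ for all $z$, and $u_z\ge1$ for $|z|=r$.

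When $Y_z$ is resampled, $u_z$ is uniform on an interval of length at most $2$. Its upper endpoint is at least the minimum of:

* $t_z$;
* $u_{z'}$, over the neighbours $z'\in\Pi$ of $z$ with $|z'|=|z|+1$;
* $u_{z'}+2$, over the neighbours $z'\in\Pi$ of $z$ with $|z'|=|z|-1$.

Perform two sweeps of such resamplings, each in order of decreasing $|z|$. They preserve the conditional law given $\mathcal G$.

The first sweep visits $0\le|z|<r$. An update *succeeds* if it gives $u_z\ge-1+|z|/r$. If all earlier updates succeeded, the upper endpoint is at least $-1+(|z|+1)/r$. So the update succeeds with probability at least $1/(2r)$.

The second sweep visits $1\le|z|<r$. An update succeeds if it gives $u_z\ge t_z|z|/r$. If all earlier updates succeeded, the neighbours closer to $0$ have $u_{z'}\ge-1$, and the upper endpoint is at least $t_z(|z|+1)/r$. So the update succeeds with probability at least $t_z/(2r)$.

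If every update succeeds, then $\mathcal E$ holds. Hence
$$\mathbb P(\mathcal E\mid\mathcal G)\ge(2r)^{-2|B_r|}\prod_{z\in B_r\setminus\{0\}}t_z.\tag{9}$$

*Step 2: a density bound.* We first show that $\mathbb E|I_x|^2\ge1/16$. Pin an even vertex. The admissible configurations have Lebesgue volume $\mathcal Z\ge1$. The even heights have density $\mathcal Z^{-1}\prod_{x\text{ odd}}|I_x|$, supported on a set of volume at most $4^{L^d/2}$. Hence
$$\mathbb E\prod_{x\text{ odd}}|I_x|^{-1}\le4^{L^d/2}.$$
Jensen's inequality and translation invariance give $\mathbb E\log|I_x|\ge-\log4$, and so $\mathbb E|I_x|^2\ge1/16$.

Now fix a deterministic $r\geq 2$. Let $V\in\mathbb R^n$, with $n=2(|B_r|-1)$, have coordinates $X_z-X_0+|z|$ and $Z_z-Z_0+|z|$ for $z\in B_r\setminus\{0\}$. It takes values in $[0,2r]^n$. It is log-concave, being an affine image of a uniform point of a convex body.

Each coordinate $V_i$ involves a height $h_x$ that occurs in no other coordinate. Conditioning on all other heights shows that, for every unit vector $a$,
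$$\operatorname{Var}(a\cdot V)\ge\max_ia_i^2\cdot\frac{\mathbb E|I_x|^2}{12}\ge\frac1{192n}.$$
A log-concave density on $\mathbb R^n$ with identity covariance is at most $2^{8n}n^{n/2}$ [LV, Theorem 5.14]. So the density of $V$ is at most $(Cn)^n$. Since $\prod_zt_z\ge\prod_i\min(1,V_i)$,
$$\mathbb E\prod_{z\in B_r\setminus\{0\}}t_z^{-7/8}\le(Cn)^n(8+2r)^n\le e^{Cr^{d-1}\log r}.\tag{10}$$

*Step 3: summation.* Split (7) according to the value of $\mathbf r$. Apply (9), and then Hölder's inequality with exponents $7/6$ and $7$. By (8) and (10), the left side of (7) is at most
$$C\sum_{r\ge2}\exp\big(Cr^{d-1}\log r-cr^d\big)\le C.\qquad\square$$

*Proof of (2).* Let $A\subset\Pi$ have $N$ elements, and put $A'=\{y\in A:\gamma_y\ge1/N\}$. We use $1\le\frac12(\gamma_y/\gamma_z+\gamma_z/\gamma_y)$, the symmetry of $K$, and Lemma 7:
$$\operatorname{Var}\Big(\sum_{y\in A'}Y_y\Bigm|\mathcal F\Big)\le\sum_{z\in A'}\frac1{\gamma_z}\sum_{y\in A'}\gamma_yK_{yz}\le2N^{1/4}\sum_{z\in A}\gamma_z^{-3/4}.$$
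Since $K_{yz}\le1$, we also have
$$\operatorname{Var}\Big(\sum_{y\in A\setminus A'}Y_y\Bigm|\mathcal F\Big)\le N\,|A\setminus A'|\le N^{1/4}\sum_{z\in A}\gamma_z^{-3/4}.$$
The variance of the full sum is at most twice the sum of these two variances. Taking expectations and using Lemma 8 gives (2). By Lemma 4, this completes the proof of Theorem 1(1). ∎

## 6. Infinite volume and colourings

Let $d\ge3$ and consider a discrete model. On admissible functions on $\mathbb T$ that are even at even vertices, now without any pinning, define the probability measure
$$\nu_L(h)\propto W(h)\exp\Big(-L^{-d}\sum_xh_x^2\Big).$$

**Lemma 9.** We have $\nu_L(h_x^2)\le C$, and $\nu_L(\bar h_n^2)^{1/2}\le\sqrt2+Cn^{-1/4}$ for even $n\le L$.

*Proof.* Write $L^{-d}\sum_xh_x^2=v+\bar h^2$, where $v=L^{-d}\sum_x(h_x-\bar h)^2$. By Lemma 4, $\mathbb Ev\le C$.

Given $h$ modulo constants, $\bar h$ ranges over a coset of $2\mathbb Z$, with weight $e^{-t^2}$ at $t$. These weights sum to a number in $[e^{-1},2]$. By Jensen's inequality, the $\nu_L$-law of $h$ modulo constants therefore has density at most $2e^{1+\mathbb Ev}\le C$ with respect to $\mathbb P$. So both bounds of Lemma 4 hold under $\nu_L$.

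The conditional second moment of $\bar h$ is at most
$$1+\sum_{|t|>1}(t^2-1)e^{-(t^2-1)}\le1+\frac2e+0.01<2,$$
where $t$ runs over the coset. The triangle inequality finishes the proof. ∎

*Proof of Theorem 1(3).* By Lemma 9, the measures $\nu_L$ are locally tight, with bounded second moments. They are invariant under even translations. An admissible change on a fixed finite set alters the exponent by $O(L^{-d}(1+|h_0|))$. Hence every subsequential limit is a Gibbs measure with the stated properties. ∎

From now on, $M=1$.

*Proof of Theorem 2(1).* We use the FKG property of $|h|$, an idea from [BHM]; see also [CPST].

Let $a=|h|$, and let $k(a)$ be the number of connected components of $\{a\ne0\}$. Given $a$, these components carry independent uniform signs. Under $\nu_L$ or $\mu_\Lambda$, the weight of the nonnegative homomorphism $a$ is $2^{k(a)}$ times a product of single-site factors.

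All odd vertices belong to $\{a\ne0\}$. Adding an even vertex to this set changes $k$ by one minus the number of components met by its neighbours. This change is nondecreasing in the set. So $k$ is supermodular, and $a$ satisfies the FKG inequality.

The event $\{a=0\text{ on }\partial\Lambda\}$ is decreasing. The conditional mean of $h_xh_y$ given $a$ equals
$$a_xa_y\,\mathbf 1[x\text{ and }y\text{ are connected in }\{a\ne0\}],$$
which is increasing. Conditioned on vanishing on $\partial\Lambda$, the $\nu_L$-law of $h|_\Lambda$ tends to $\mu_\Lambda$ as $L\to\infty$. Hence $\mu_\Lambda(h_xh_y)\le\liminf_L\nu_L(h_xh_y)$ for $x,y\in\Lambda$. By Lemma 9,
$$\mu_\Lambda(h_x^2)\le C,\qquad\mu_\Lambda(\bar h_n^2)^{1/2}\le\sqrt2+Cn^{-1/4},\tag{11}$$
where $n$ is even and $\{1,\dots,n\}^d\subset\Lambda$.

For convergence, fix a finite set $B$. Let $\omega_B$ consist of $a|_B$ together with the connectivity relation that $\{a\ne0\}$ induces on $B$. It determines the conditional law of $h|_B$. It is an increasing function of $a$, with values in a countable poset in which each element has finitely many predecessors.

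If $B\subset\Lambda\subset\Lambda'$, then $\mu_\Lambda$ arises from $\mu_{\Lambda'}$ by conditioning on a decreasing event. So $\mu_\Lambda(\omega_B\le u)$ is nonincreasing in $\Lambda$ for every $u$. Möbius inversion and the tightness from (11) show that the law of $\omega_B$ converges, with a limit that does not depend on the exhausting sequence. Thus $\mu_\Lambda$ converges to a Gibbs measure $\mu$. It is invariant under even translations and under $h\mapsto-h$, and it satisfies (11). ∎

*Proof of Theorem 2(2).* We use the standard Kempe chain switch. Let $A_x$ be the event that $x$ is joined to $\partial\Lambda$ by a path coloured with $0$ and $1$. Exchange the colours $0$ and $1$ on every $\{0,1\}$-coloured component that avoids $\partial\Lambda$. This is a measure-preserving involution.

On $A_x$, we have $f_x=0$ if $x$ is even and $f_x=1$ if $x$ is odd. Hence
$$\mu_\Lambda(f_x=0)-\mu_\Lambda(f_x=1)=\pm\mu_\Lambda(A_x),$$
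with the plus sign for even $x$. So $\mu_\Lambda(A_x)$ converges to a limit $p_{\rm e}$ or $p_{\rm o}$, according to the parity of $x$. Since $A_x\subset\bigcup_{y\sim x}A_y$, either both limits vanish or both are positive.

Suppose both vanish. On any fixed finite set, the involution then acts as the transposition $(0\,1)$ with probability tending to one. So the $\mu$-law of $f$ is invariant under $(0\,1)$. It is also invariant under $(1\,2)$, and hence under $f\mapsto f+2$.

The parities of the heights are fixed, so the colouring of a box determines its heights up to adding a common multiple of $6$. Thus $\bar h_n\bmod6$ is a function of $f$, and it increases by $2$ under $f\mapsto f+2$. Its law is therefore invariant under adding $2$, which forces
$$\mu(\bar h_n^2)\ge\min_{|t|\le1}\frac{(t-2)^2+t^2+(t+2)^2}3=\frac83.$$
This contradicts (11) for large $n$.

So $p_{\rm e},p_{\rm o}>0$. As the colours $1$ and $2$ are equally likely, the claim holds with $\varepsilon=\frac23p_{\rm e}$ and $\varepsilon'=\frac23p_{\rm o}$. ∎

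*Proof of Theorem 2(3).* Let $N_n$ be the number of proper 3-colourings of $\{0,\dots,n\}^d$. No periodic measure on colourings has entropy per site greater than $s=\lim n^{-d}\log N_n$.

Among the homomorphisms on this cube that vanish at $0$, at least $N_ne^{-Cn^{d-1}}$ share the same boundary values. Reflect these boundary values repeatedly to tile $\mathbb Z^d$, and fill the tiles independently. Every choice of fillings gives a homomorphism bounded by $dn$.

Fix a small $\tau>0$ and let $D=[-N,N]^d\cap\mathbb Z^d$. Apply (11) on a $\tau N/2$-net and use the Lipschitz property. This shows that $|h|\le\tau N$ on $\partial D$ with $\mu$-probability tending to one as $N\to\infty$.

For large $N$, such boundary values are compatible with every filling of the tiles in $D$ at distance at least $2\tau N$ from $\partial D$. Indeed, a 1-Lipschitz partial function $g$ with the correct parities extends to the homomorphism $x\mapsto\min_z(g_z+\|x-z\|_1)$. By the Gibbs property, the entropy per site of $f$ is at least $(1-C\tau)(n^{-d}\log N_n-C/n)$. Letting $\tau\to0$ and $n\to\infty$ shows that it equals $s$. By part (2), the six images of this law under permutations of colours and sublattices are distinct.

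Finally, average the law of $f$ with its translate by $e_1$. This gives a shift-invariant measure of maximal entropy. By the ergodic theorem, $\lim_n\bar h_{2n}\bmod3$ exists almost surely and is a shift-invariant function of $f$. It therefore equals a constant $t$ on some ergodic component of maximal entropy. Adding $1$ or $2$ to all colours gives ergodic measures of maximal entropy on which it equals $t+1$ or $t+2$. These three measures are distinct. ∎
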